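\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\title[Q-prime curvature and the Bergman kernel]{Q-prime curvature and the logarithmic term of the Bergman kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{\it Definition}
\newtheorem{rem}[lem]{\it Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\lp}{\operatorname{lp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Scal}{\operatorname{Scal}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pa}{\partial}
\newcommand{\conj}{\overline}
\newcommand{\wt}{\widetilde}
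\newcommand{\wh}{\widehat}
\newcommand{\vp}{\varphi}

\begin{document}

\begin{abstract}
We show that the boundary value of the logarithmic coefficient of the Bergman kernel is a gradient. It is the first variation of a biholomorphic invariant, which we construct for all strictly pseudoconvex domains in Stein manifolds. The invariant is given by a formula of Riemann-Roch type whose first term is the total $Q$-prime curvature, and in $\bC^2$ it reduces to the Burns-Epstein invariant. We also prove that the logarithmic coefficient satisfies moment identities of every order. In particular, on a strictly star-shaped domain its boundary value either changes sign or vanishes identically.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a relatively compact strictly pseudoconvex domain, with $C^\infty$ boundary $M$, in a Stein manifold of dimension $N=n+1\ge2$. Let $\rho$ be a defining function, positive in $D$. The Bergman kernel on the diagonal is a volume form $K$ on $D$, and by Fefferman \cite{F} and Boutet de Monvel-Sj\"ostrand \cite{BS},
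\begin{equation}\label{feff}
K=\phi\,\rho^{-N-1}+\psi\log\rho
\end{equation}
with volume forms $\phi,\psi$ smooth on $\conj D$. The Taylor series of $\psi$ along $M$ depends only on the germ of $M$, and its leading term $\psi|_M$ is one of the basic local invariants of CR geometry. It has been harder to give $\psi$ a global meaning. Hirachi \cite{H1} obtained a global invariant by integrating the logarithmic term of the Szeg\"o kernel, but that invariant is unchanged by deformations, and Boutet de Monvel \cite{BdM} proved that it is always zero.

For $N=2$ there is a good answer. Graham \cite{Gr} showed that $\psi|_M$ is a constant multiple of the obstruction function of the complex Monge-Amp\`ere equation, and the latter is the gradient of the Burns-Epstein invariant \cite{BE1}, \cite{CL}, \cite{H2}. The total $Q$-prime curvature $\conj Q{}'$, defined by Case and Yang \cite{CaY} for $N=2$ and by Hirachi \cite{H2} in general, extends the second fact to all dimensions: its gradient is the obstruction function \cite{HMM}. Graham's identity, however, is a two-dimensional result. We know of no earlier variational interpretation of $\psi|_M$ for $N\ge3$.

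This paper supplies one. We begin with a heuristic account. Put $\vp=-\log\rho$, and consider the Gram matrix $G_k$ of a fixed basis of holomorphic $N$-forms for the weight $\rho^k=e^{-k\vp}$. If $K_k$ is the weighted Bergman kernel, then formally
$$
\delta\log\det G_k=-k\int_D\delta\vp\cdot K_ke^{-k\vp},\qquad
K_ke^{-k\vp}\sim\sum_{j\ge0}b_j\,k^{N-j}.
$$
Each coefficient in the large $k$ expansion of $\log\det G_k$ is thus a functional of $\vp$ with gradient $-b_j$. These functionals diverge at $M$, but they have logarithmic parts; we write $\lp\Lambda$ for the coefficient of $\log\epsilon$ in $\int_{\rho>\epsilon}\Lambda$. The top coefficient is the Monge-Amp\`ere energy, and Hirachi's formula \cite[Th.\ 5.6]{H2} says that its logarithmic part is a multiple of $\conj Q{}'$ when $\rho$ is Fefferman's defining function. We use the constant term instead. Its gradient $-b_{N+1}$ turns out to be smooth up to $M$, with boundary value $\psi$, for every choice of $\rho$. The constant term itself can be found from the anomaly formula for Quillen metrics.

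The outcome is the following formula. Assume that $\vp$ is strictly plurisubharmonic, let $\omega=dd^c\vp$, and set
\begin{equation}\label{defB}
\calB(D)=\sum_{p=0}^{n}\lp\big(d\vp\wedge d^c\vp\wedge\Phi_p\wedge\omega^{n-p}\big)-\int_D\Phi_N+\lp\beta .
\end{equation}
Here $\Phi_p$ are explicit characteristic forms of the ambient metric of $\rho$, read off from the Todd class. The form $\beta$ is a universal polynomial in the curvature of $\omega$, which comes from analytic torsion. Our main result (Theorem \ref{main}) is that \emph{$\calB(D)$ does not depend on $\rho$, is a biholomorphic invariant, and satisfies}
\begin{equation}\label{varB}
\frac{d}{dt}\Big|_{t=0}\calB(D_t)=\int_M\iota_V\psi
\end{equation}
\emph{for every smooth family of domains $D_t$ with $D_0=D$ whose boundary moves with velocity $V$.} So the domains with $\psi|_M=0$ are exactly the critical points of $\calB$. No pseudo-Einstein contact form is needed. When $\omega$ is asymptotically Einstein, the term $p=0$ of \eqref{defB} is an explicit nonzero multiple of $\conj Q{}'$ (Theorem \ref{thmQ}). For $D\subset\bC^2$, the whole formula collapses to
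\begin{equation}\label{dim2}
\calB(D)=\frac14\mu(M)-\frac18\chi(D),
\end{equation}
where $\mu$ is the Burns-Epstein invariant (Theorem \ref{thm2}).

The invariance of $\calB$ imposes global constraints on $\psi$. One has $\int_M\iota_Z\psi=0$ for every holomorphic vector field $Z$. Hence on a strictly star-shaped domain in $\bC^N$, for example a convex one, $\psi|_M$ takes both signs unless it is zero (Corollary \ref{corsign}). This identity is the first of an infinite series. If $D\subset\bC^N$ and $\psi=\rho^{m-1}\wh\psi\,dV$ with $\wh\psi$ smooth, then
\begin{equation}\label{moment}
\int_M\wh\psi\;s(z,\pa\rho)\,\frac{dS}{|\nabla\rho|}=0
\end{equation}
for every form $s(z,\xi)$ of degree $m$ in $\xi$ with holomorphic coefficients (Theorem \ref{thmmom}). For $N=2$, identities of this kind with $m=1,2$ are due to Curry and Ebenfelt \cite{CE}, who used them to prove rigidity theorems for obstruction flat boundaries.

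Several ingredients come from earlier work. The passage from logarithmic terms to the coefficients $b_j$ by a disk bundle goes back to Ligocka \cite{Li}, Engli\v s \cite{En} and Lu-Tian \cite{LT}; see also Ebenfelt-Xiao-Xu \cite{EXX}. The functional $\log\det G_k$ on a compact manifold was used by Donaldson \cite{Do}, and its expansion was derived from the Quillen metric, for Riemann surfaces, in \cite{KMMW}. The integrals $\int_D\Phi_N$ are the characteristic numbers of Burns and Epstein \cite{BE2}. For Fefferman's defining function, logarithmic parts like those with $p\ge1$ in \eqref{defB} were introduced by Marugame \cite{M2}; see also \cite{T} and \cite{V}. What we add is that one particular combination of such terms, corrected by $\beta$, has the Bergman logarithmic term as its gradient.

The sections are arranged as follows. In \S2 we write the Todd form in terms of the ambient curvature. In \S3 we identify $\psi|_M$ with the boundary value of $-b_{N+1}$, and in \S4 we find a Lagrangian for $b_{N+1}$. The main theorem and the relation to $\conj Q{}'$ are proved in \S5. Domains in $\bC^2$ are treated in \S6, and \S7 proves \eqref{moment}.

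\begin{rem}\rm
The central open question about $\psi$ is Ramadanov's conjecture \cite{Ra}, that a domain in $\bC^N$ for which $\psi$ vanishes to infinite order along $M$ has spherical boundary. It is known for $N=2$ \cite{Gr}; see \cite{LS} for recent local results on circle bundles. We do not settle it. Our results turn its leading equation, $\psi|_M=0$, into an Euler-Lagrange equation in all dimensions. We also do not compute $\beta$ explicitly.
\end{rem}

\noindent{\em Notations.}
Indices $I,J$ range over $0,\dots,N$, and $a,b,j,l$ over $1,\dots,N$ when they refer to coordinates. We set $d^c=\frac{i}{4\pi}(\conj\pa-\pa)$, so that $dd^c=\frac{i}{2\pi}\pa\conj\pa$. Curvature forms include the factor $i/2\pi$. The boundary $M$ is oriented by Stokes' theorem, and $dV$, $dS$ are the Euclidean volume and surface elements.

\section{The Todd form and the ambient curvature}

\subsection{Logarithmic parts}
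We call a defining function $\rho\in C^\infty(\conj D)$ {\em admissible} if $\vp=-\log\rho$ is strictly plurisubharmonic in $D$. Since $D$ lies in a Stein manifold, there is a $\rho$ with $-\rho$ strictly plurisubharmonic near $\conj D$, and such a $\rho$ is admissible. If $\rho_0,\rho_1$ are admissible, so is $\rho_0^{1-t}\rho_1^t$ for $0\le t\le1$.

A {\em Laurent form} is a form $\rho^{-m}\eta$ with $\eta$ smooth on $\conj D$. If $\Lambda$ is a Laurent form of top degree, then Taylor expansion in a collar gives
$$
\int_{\rho>\epsilon}\Lambda=\sum_{j=1}^{m-1}c_j\epsilon^{-j}+(\lp\Lambda)\log\epsilon+O(1),
$$
and this defines $\lp\Lambda$. We write $\Lambda\equiv\Lambda'$ if $\Lambda-\Lambda'=d\Xi$ for a Laurent form $\Xi$.

We will consider smooth families $(D_t,\rho_t)$ of domains with admissible defining functions. Then $\delta$ denotes $d/dt$ at $t=0$, taken at a fixed point of the ambient manifold, and
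$$
f=\delta\vp=-\delta\rho/\rho .
$$
The velocity of the boundary is a vector field $V$ with $\delta\rho+V\rho=0$ on $M$.

\begin{lem}\label{lplem}
{\rm(i)} If $\Lambda\equiv\Lambda'$, then $\lp\Lambda=\lp\Lambda'$.

{\rm(ii)} If $\xi$ and $\eta$ are smooth on $\conj D$, of degrees $2N-1$ and $2N$, then
$$
\lp(d\log\rho\wedge\xi)=\int_M\xi,\qquad \lp(f\eta)=\int_M\iota_V\eta .
$$

{\rm(iii)} If $\Lambda_t=\rho_t^{-m}\eta_t$ with $\eta_t$ smooth in $t$ and up to the boundary, then $\delta\lp\Lambda=\lp\delta\Lambda$.

{\rm(iv)} Let $\calD$ be a linear differential operator from functions to top degree forms, with Laurent coefficients. If $\int_D\calD u=0$ for all $u\in C_0^\infty(D)$, then $\lp\calD u=0$ for every Laurent function $u$.
\end{lem}

\begin{proof}
For (i), note that $\int_{\rho=\epsilon}\Xi$ is a power of $\epsilon$ times a smooth function of $\epsilon$. The first formula of (ii) is Stokes' theorem for $(\log\rho)\xi$. The second follows, because $f\eta-d\log\rho\wedge\iota_V\eta$ is smooth on $\conj D$.

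For (iii), choose diffeomorphisms $F_t\colon\conj D\to\conj D_t$ with $F_0=\mathrm{id}$ and $\rho_t\circ F_t=\rho$ near $M$, and let $W=\delta F$. Then $\delta\lp\Lambda=\lp\delta(F^*\Lambda)=\lp(\delta\Lambda+d\iota_W\Lambda)$, and (i) applies.

For (iv), integration by parts gives $\calD u\equiv u\,\calD^*1$, and $\calD^*1=0$ by hypothesis.
\end{proof}

\subsection{The ambient curvature}
Let $g_{j\conj l}=\vp_{j\conj l}$, let $\omega=dd^c\vp$, and let $R$ be the curvature of $g$, an endomorphism valued $(1,1)$-form. Following Burns and Epstein \cite{BE2}, put
$$
\Theta=R+\omega I+\kappa,\qquad \kappa^a{}_b=\frac{i}{2\pi}dz^a\wedge g_{b\conj l}\,d\conj z^l .
$$
In components, $\Theta_{b\conj aj\conj l}=R_{b\conj aj\conj l}+g_{b\conj a}g_{j\conj l}+g_{j\conj a}g_{b\conj l}$. This tensor is symmetric in $b,j$ and in $\conj a,\conj l$. With $u=g^{-1}\delta g$, we therefore have
\begin{equation}\label{kappa}
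\Theta\kappa=\kappa\Theta=0,\quad \kappa^2=-\omega\kappa,\quad \tr\kappa=\omega,\quad \tr(u\kappa)=dd^cf .
\end{equation}

In a coordinate chart, define a hermitian form on the trivial bundle with frame $e_0,\dots,e_N$ by
$$
H_{I\conj J}=-\pa_I\pa_{\conj J}\big(|z^0|^2\rho\big)\big|_{z^0=1}.
$$
This is the ambient metric of $\rho$ along the slice $z^0=1$. Over $D$, in the frame $E_0=e_0$, $E_j=e_j+\vp_je_0$, its matrix is
\begin{equation}\label{Hdiag}
\begin{pmatrix}-\rho&0\\0&\rho g\end{pmatrix}.
\end{equation}
The form $H$ is smooth up to $M$, and it is nondegenerate there by strict pseudoconvexity. So its curvature $\wh\Theta$ and the endomorphism $U=H^{-1}\delta H$ are smooth up to $M$. Since $\det g=\rho^{-N-1}|\det H|$, we also see that every polynomial in $g^{-1}$ and the derivatives of $\vp$ is Laurent.

\begin{lem}\label{amb}
In the frame $E_I$,
$$
\wh\Theta=\begin{pmatrix}0&0\\0&\Theta\end{pmatrix},\qquad
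U+fI=\begin{pmatrix}0&*\\ *&u\end{pmatrix}.
$$
\end{lem}

\begin{proof}
The first statement is unaffected by a holomorphic change of $z$. It is also unaffected by adding $2\Re h$ to $\vp$ with $h$ holomorphic, since this is undone by $z^0\mapsto e^hz^0$. So it is enough to check it at a point $z=0$ where
$$
\vp=|z|^2-\tfrac14R_{b\conj aj\conj l}\,z^bz^j\conj z^a\conj z^l+O(|z|^5).
$$
In the coordinates $\zeta^0=z^0$, $\zeta^j=z^0z^j$, we then have
$$
-|z^0|^2\rho=-|\zeta^0|^2+|\zeta|^2-\tfrac14|\zeta^0|^{-2}\,\Theta_{b\conj aj\conj l}\,\zeta^b\zeta^j\conj\zeta{}^a\conj\zeta{}^l+O(|\zeta|^5).
$$
The curvature of this potential at $(1,0)$ is $\Theta$, and it has no components with an index $0$.

For the second statement, differentiate \eqref{Hdiag}. The variation of $E_j$ is a multiple of $E_0$, so it does not affect the diagonal blocks. These are $-f$ and $u-fI$.
\end{proof}

Let $P$ be an invariant polynomial, and let $h$ be a varying nondegenerate hermitian metric with curvature $F$. We use the Bott-Chern variation
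$$
\wt P=\frac{d}{ds}\Big|_{s=0}P\big(F+s\,h^{-1}\delta h\big),\qquad\text{which satisfies}\quad \delta P(F)=-dd^c\wt P .
$$
By Lemma \ref{amb}, the forms $P(\wh\Theta)$ and $\wt P$ attached to $H$ can be written in terms of $\Theta$, $u$ and $f$. So they do not depend on the chart. They are smooth on $\conj D$, and $P(\wh\Theta)$ is closed.

\subsection{The Todd form}
Let $\tau(x)=x/(e^x-1)$, and let $\sfT(A)$ be the part of degree $N+1$ of $\det\tau(A)$. Define invariant polynomials $\Phi_p$ of degree $p$ in a matrix $Y$ of size $N+1$ by
\begin{equation}\label{defPhi}
\sfT(Y-xI)=\sum_{p=0}^{N+1}\Phi_p(Y)\,x^{N+1-p}.
\end{equation}
We abbreviate $\Phi_p(\wh\Theta)$ to $\Phi_p$, and write $\wt\Phi_p$ for its Bott-Chern variation. The symbol $\wt\sfT$ will always denote the Bott-Chern variation of $\sfT$ for the metric $g$ on the tangent bundle. It is an $(N,N)$-form.

\begin{prop}\label{todd}
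One has
$$
\wt\sfT\equiv\sum_{p=0}^{N+1}\Big(\wt\Phi_p\wedge\omega^{N+1-p}-(N+1-p)f\,\Phi_p\wedge\omega^{N-p}\Big).
$$
\end{prop}

\begin{proof}
Let $q$ be a power series, and put $q_1(x)=(q(0)-q(-x))/x$. By \eqref{kappa},
$$
q(R)=q(\Theta-\omega I)-q_1(\omega)\,\kappa .
$$
Together with Lemma \ref{amb}, this gives
\begin{align*}
\tr q(R)&=\tr q(\wh\Theta-\omega I)-q(0),\\
\tr\big(u\,q(R)\big)&=\tr\big((U+fI)\,q(\wh\Theta-\omega I)\big)-q_1(\omega)\wedge dd^cf .
\end{align*}
Apply the first formula to $q=\log\tau$, for which $q(0)=0$, and the second to $q=(\log\tau)'$. We find that
$$
\frac{d}{ds}\Big|_{s=0}\det\tau(R+su)\quad\text{and}\quad
\frac{d}{ds}\Big|_{s=0}\det\tau\big(\wh\Theta+sU-(\omega-sf)I\big)
$$
differ by the product of $dd^cf$ and a closed Laurent form. Now take the parts of degree $(N,N)$ and use \eqref{defPhi}.
\end{proof}

\section{Weighted Bergman kernels}

We recall the Tian-Catlin-Zelditch expansion in the form that we need. There are $(N,N)$-forms $b_j(\vp)$, each of which is $\omega^N$ times a universal polynomial in the curvature of $g$ and its covariant derivatives, with $b_j(\lambda\vp)=\lambda^{N-j}b_j(\vp)$, such that
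\begin{equation}\label{TYZ}
K_ke^{-k\vp}\sim\bfb:=\sum_{j\ge0}b_j(\vp)\,k^{N-j}\qquad(k\to\infty)
\end{equation}
in the following two situations.
\begin{enumerate}
\item[(a)] $X$ is compact, $e^{-\vp}$ is a positively curved metric on a line bundle $L$, and $K_k$ is the Bergman kernel of $H^0(X,K_X\otimes L^k)$. The expansion is uniform over compact smooth families of metrics \cite[Th.\ 4.1.1]{MM}.
\item[(b)] $D\subset\bC^N$ is bounded and pseudoconvex, and $K_k$ is the Bergman kernel of $D$ for the weight $e^{-k\vp}$. The expansion is locally uniform \cite{En}, \cite{BBS}, \cite[Th.\ 6.1.1]{MM}.
\end{enumerate}

For $k>j$, the coefficient of $t^k$ in $(1-t)^j\log(1-t)$ is
$$
c_j(k)=\frac{(-1)^{j+1}j!}{k(k-1)\cdots(k-j)} .
$$
We regard it also as a power series in $1/k$.

\begin{lem}\label{hartogs}
Let $D\subset\bC^N$, and let $-\rho$ be strictly plurisubharmonic on $\conj D$. There are functions $A_j,B_j\in C^\infty(\conj D)$ such that
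\begin{equation}\label{bexp}
\bfb=\Big[\sum_{j=0}^NA_j\rho^{j-N-1}\binom{k+N-j}{N-j}+\sum_{j\ge0}B_j\rho^j\,c_j(k)\Big]dV
\end{equation}
as formal series in $1/k$, and $\psi=\sum_{j<m}B_j\rho^j\,dV+O(\rho^m)$ for every $m$.
\end{lem}

\begin{proof}
The domain $\{(z,w):|w|^2<\rho(z)\}\subset\bC^{N+1}$ is smooth and strictly pseudoconvex. The measure $dV(z)\,d\arg w/2\pi$ on its boundary is smooth and positive. We identify $K_k$ with its density relative to $dV$. Then the Szeg\"o kernel for this measure, on the diagonal, is $\sum_{k\ge0}K_k(z)|w|^{2k}$ \cite{Li}. By \cite{BS},
\begin{equation}\label{szego}
\sum_{k\ge0}K_k(z)v^k=A(z,v)(\rho-v)^{-N-1}+B(z,v)\log(\rho-v),\qquad v=|w|^2 .
\end{equation}
After averaging over $\arg w$, we may take $A$ and $B$ to be smooth functions of $(z,v)$. Let $A_j(z)$ and $B_j(z)$ be the coefficients of $(\rho-v)^j$ in their Taylor expansions at $v=\rho(z)$. Setting $v=0$ in \eqref{szego} gives $\psi=B(z,0)\,dV$ to infinite order along $M$, which proves the last assertion.

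Now fix $z\in D$ and an integer $\ell$, and put $v=t\rho$. Modulo $C^\ell[0,1]$, formula \eqref{szego} reads
$$
\sum_kK_k\rho^kt^k=\sum_{j\le N}A_j\rho^{j-N-1}(1-t)^{j-N-1}+\sum_{j\le\ell}B_j\rho^j(1-t)^j\log(1-t).
$$
On the other hand, by \eqref{TYZ}, $K_k\rho^k$ is a linear combination of the $\binom{k+N-j}{N-j}$ and of $c_0(k),\dots,c_\ell(k)$, up to an error $O(k^{-\ell-2})$. The error contributes a $C^\ell$ function of $t$. The singular functions of $t$ above are linearly independent modulo $C^\ell[0,1]$, so the two sets of coefficients agree.
\end{proof}

\begin{prop}\label{bdry}
For every admissible defining function of a domain $D$ in a Stein manifold, $b_{N+1}(\vp)$ is smooth on $\conj D$ and equals $-\psi$ at the points of $M$.
\end{prop}

\begin{proof}
In the situation of Lemma \ref{hartogs}, the coefficient of $1/k$ in \eqref{bexp} is $-B_0\,dV$, and the claim follows.

In general, both $b_{N+1}$ and $\psi|_M$ are local, and neither changes when $\rho$ is multiplied by $|e^h|^2$ with $h$ holomorphic. Fix $p\in M$ and take $h=-C\sum\rho_j(p)(z^j-p^j)$ with $C$ large. Then $-|e^h|^2\rho$ is strictly plurisubharmonic at $p$, and after a quadratic change of coordinates it is strictly convex near $p$. Extend its germ to a strictly convex proper function on $\bC^N$. Lemma \ref{hartogs} applies to the domain where this function is negative.
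\end{proof}

\section{A Lagrangian for $b_{N+1}$}

Let $(X,L,\vp)$ be as in (a) of \S3, and give $X$ the K\"ahler form $\omega=dd^c\vp$. For $k\ge1$ the higher cohomology of $K_X\otimes L^k$ vanishes. Fix a basis of $H^0(X,K_X\otimes L^k)$, with Gram matrix $G_k$. Up to a constant, the $L^2$ norm of an $L^k$-valued $N$-form does not involve the K\"ahler metric. Hence
\begin{equation}\label{gram}
\delta\log\det G_k=-k\int_Xf\,K_ke^{-k\vp}.
\end{equation}
The logarithm of the squared Quillen norm of the wedge product of the basis is $\log\det G_k+\theta_k$, up to a constant, where $\theta_k$ is a fixed multiple of the logarithm of the holomorphic analytic torsion. We use two theorems about $\theta_k$.

\medskip\noindent
{\bf The anomaly formula} (Bismut-Gillet-Soul\'e \cite[Th.\ 1.22, 1.23]{BGS}).
The variation of the logarithm of the squared Quillen norm is the integral of the Bott-Chern variation of $\mathrm{Td}(TX)\,\mathrm{ch}(K_X\otimes L^k)$. Since $\mathrm{Td}(TX)\,\mathrm{ch}(K_X)=\det\tau(R)$, this says
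\begin{equation}\label{anomaly}
\delta(\log\det G_k+\theta_k)=\int_X\frac{d}{ds}\Big|_{s=0}\Big[\det\tau(R+su)\,e^{k(\omega-sf)}\Big].
\end{equation}

\noindent
{\bf The expansion of the torsion} (Finski \cite[Th.\ 1.1]{Fi}, extending Bismut-Vasserot \cite{BV}).
One has
$$
\theta_k=\sum_{j=0}^Nk^{N-j}(\alpha_j\log k+\beta_j)+o(1),
$$
where $\alpha_j$ and $\beta_j$ are integrals of local densities.

\medskip
The densities in the second theorem are obtained by a Mellin transform in time from the heat coefficients of Dai-Liu-Ma \cite[Th.\ 1.2]{DLM}. In our case the K\"ahler form is the curvature of $L$, and the auxiliary bundle is $K_X$. Those heat coefficients are then universal polynomials in the curvature of $g$ and its covariant derivatives, with coefficients that depend on time alone. So the densities are $\omega^N$ times universal polynomials of the same kind.

\begin{prop}\label{lagr}
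There is an $(N,N)$-form $\beta(\vp)$, equal to $\omega^N$ times a universal polynomial in the curvature and its covariant derivatives, and satisfying $\beta(\lambda\vp)=\beta(\vp)$, with the following property. For every strictly plurisubharmonic function $\vp$ on a complex manifold of dimension $N$, and every compactly supported variation $f=\delta\vp$,
\begin{equation}\label{EL}
\int\big(f\,b_{N+1}+\wt\sfT+\delta\beta\big)=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $-\beta$ be the density of $\beta_N$. Take a path of positively curved metrics $\vp_t$ on $L\to X$, and integrate \eqref{gram} and \eqref{anomaly} from $0$ to $t$. As $k\to\infty$, all three quantities have expansions in powers of $k$ and $\log k$ with error $o(1)$. The right-hand side of \eqref{anomaly} is a polynomial in $k$ with constant term $\int_X\wt\sfT$. Comparing constant terms gives
$$
-\int_0^t\!\!\int_X\dot\vp\,b_{N+1}-\Big[\int_X\beta\Big]_0^t=\int_0^t\!\!\int_X\wt\sfT .
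$$
Differentiating in $t$ proves \eqref{EL} on $X$.

After integration by parts, the left-hand side of \eqref{EL} is $\int f\,\mathcal E(\vp)$ for a universal differential expression $\mathcal E$. We have just shown that $\mathcal E=0$ for positive line bundles on compact manifolds. But every germ of a K\"ahler potential occurs on $\calO(1)\to\bP^N$. Indeed, normalize it to $|z|^2+O(|z|^3)$, and glue it to $\log(1+|z|^2)$ with a cut-off function at a small scale. Hence $\mathcal E=0$ always.

Finally, for fixed $f$, the forms $f\,b_{N+1}$ and $\wt\sfT$ are homogeneous of degree $-1$ in $\vp$. So \eqref{EL} remains true if $\beta$ is replaced by its homogeneous component of degree $0$.
\end{proof}

\section{The invariant $\calB$}

\subsection{Definition and first variation}

\begin{defn}\rm
For an admissible defining function $\rho$ of $D$, let $\calB(D,\rho)$ be the right-hand side of \eqref{defB}, with $\Phi_p$ given by \eqref{defPhi} and $\beta$ by Proposition \ref{lagr}.
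\end{defn}

\begin{thm}\label{main}
Let $D$ be a relatively compact strictly pseudoconvex domain with smooth boundary in a Stein manifold of dimension $N\ge2$.

{\rm(i)} The number $\calB(D)=\calB(D,\rho)$ does not depend on $\rho$.

{\rm(ii)} Biholomorphic domains have the same value of $\calB$.

{\rm(iii)} If $D_t$ is a smooth family of domains with $D_0=D$ and boundary velocity $V$, then $\delta\calB=\int_M\iota_V\psi$.
\end{thm}

\begin{proof}
We compute the variation of $\calB(D,\rho)$ for an arbitrary family $(D_t,\rho_t)$. Put
$$
\Lambda_p=\wt\Phi_p\wedge\omega^{N+1-p}-(N+1-p)f\,\Phi_p\wedge\omega^{N-p},
$$
so that $\wt\sfT\equiv\sum_{p=0}^{N+1}\Lambda_p$ by Proposition \ref{todd}.

First let $p\le n$, and write $m=n-p$. The form $S=\Phi_p\wedge\omega^m$ is closed, and $\delta S=dd^c\gamma$ with
$$
\gamma=-\wt\Phi_p\wedge\omega^m+mf\,\Phi_p\wedge\omega^{m-1}.
$$
Since $dd^c(d\vp\wedge d^c\vp)=-\omega^2$, integration by parts gives
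\begin{align*}
\delta(d\vp\wedge d^c\vp\wedge S)&=2\,df\wedge d^c\vp\wedge S+d\vp\wedge d^c\vp\wedge dd^c\gamma\\
&\equiv-2f\,\omega\wedge S-\gamma\wedge\omega^2=\Lambda_p .
\end{align*}
All the forms that occur here are Laurent; the function $\vp$ appears only through its derivatives. By Lemma \ref{lplem} (i) and (iii), the $p$th term of \eqref{defB} has variation $\lp\Lambda_p$.

Next let $p=N$. We have
$$
\wt\Phi_N\wedge\omega\equiv-d\vp\wedge d^c\wt\Phi_N=d\log\rho\wedge d^c\wt\Phi_N .
$$
So Lemma \ref{lplem} (ii) and $\delta\Phi_N=-dd^c\wt\Phi_N$ give
$$
\lp\Lambda_N=\int_Md^c\wt\Phi_N-\int_M\iota_V\Phi_N=-\delta\int_D\Phi_N .
$$
The last form $\Lambda_{N+1}=\wt\Phi_{N+1}$ is smooth on $\conj D$, so $\lp\Lambda_{N+1}=0$.

Adding these results, we obtain $\delta\calB(D,\rho)=\lp(\wt\sfT+\delta\beta)$. By Proposition \ref{lagr}, Lemma \ref{lplem} (iv) applies to the operator $f\mapsto f\,b_{N+1}+\wt\sfT+\delta\beta$. Using also Proposition \ref{bdry} and Lemma \ref{lplem} (ii), we conclude that
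\begin{equation}\label{key}
\delta\calB(D,\rho)=-\lp(f\,b_{N+1})=\int_M\iota_V\psi .
\end{equation}

Along the path $\rho_0^{1-t}\rho_1^t$ the domain is fixed, so \eqref{key} vanishes. This proves (i). Any smooth family $D_t$ has defining functions $\rho_t$ with $-\rho_t$ strictly plurisubharmonic for small $t$, so (iii) follows from \eqref{key} as well.

For (ii), a biholomorphism $F\colon D\to D'$ extends to a diffeomorphism of the closures \cite{F}. If $\rho'$ is admissible for $D'$, then $\rho=\rho'\circ F$ is admissible for $D$. Every integrand in \eqref{defB} is built naturally from $\vp$, so $\calB(D,\rho)=\calB(D',\rho')$.
\end{proof}

\begin{cor}\label{corsign}
If $Z$ is a holomorphic vector field near $\conj D$, then $\int_M\iota_Z\psi=0$. If $\Re Z$ points strictly outward along $M$ for some such $Z$, then $\psi|_M$ takes both signs or vanishes identically.
\end{cor}

\begin{proof}
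The flows of the real and imaginary parts of $Z$ carry $D$ to biholomorphic domains. Apply Theorem \ref{main} (ii) and (iii).
\end{proof}

\subsection{Relation to the total $Q$-prime curvature}

\begin{thm}\label{thmQ}
Suppose that $r$ is an admissible defining function whose metric is asymptotically Einstein in the sense of \cite{H2}. Such an $r$ exists if $D\subset\bC^N$. Then
\begin{equation}\label{BQ}
\calB(D)=\frac{(-1)^n\gamma_N}{2(n!)^2(2\pi)^N}\,\conj Q{}'(M)
+\sum_{p=1}^{n}\lp\big(d\vp\wedge d^c\vp\wedge\Phi_p\wedge\omega^{n-p}\big)-\int_D\Phi_N+\lp\beta,
\end{equation}
where
$$
\gamma_N=\frac1{(N+1)!}\int_0^1t(t+1)\cdots(t+N)\,dt>0 .
$$
For the unit ball, $\calB=(-1)^n\gamma_N$.
\end{thm}

\begin{proof}
For the existence of $r$, see \cite[Th.\ 2.5]{H2}. By \eqref{defPhi}, $\Phi_0$ is the residue of $(1-e^{-x})^{-N-1}dx/x$ at $x=0$. The substitution $y=1-e^{-x}$ shows that it is the coefficient of $y^{N+1}$ in
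$$
\frac{-y}{(1-y)\log(1-y)}=\int_0^1(1-y)^{-t}dt .
$$
Thus $\Phi_0=\gamma_N$. Hirachi's formula \cite[Th.\ 5.6]{H2} states that
$$
\lp\big(\|d\log r\|^2dv_g\big)=\frac{(-1)^n}{(n!)^3}\,\conj Q{}',
$$
where the K\"ahler form of $g$ is $2\pi\omega$. Since
$$
\|d\log r\|^2dv_g=\frac{2(2\pi)^N}{n!}\,d\vp\wedge d^c\vp\wedge\omega^n,
$$
we get \eqref{BQ}.

For the ball, take $r=1-|z|^2$. Then $\Theta=0$, and $\beta$ is a constant multiple of $\omega^N\equiv0$. The integral of $d\vp\wedge d^c\vp\wedge\omega^n$ over $r>\epsilon$ is $\int_0^{1-\epsilon}t^N(1-t)^{-N-1}dt$, whose logarithmic coefficient is $(-1)^n$.
\end{proof}

\section{Domains in $\bC^2$}

In this dimension the torsion term drops out, and the formula can be evaluated.

\begin{thm}\label{thm2}
If $D\subset\bC^2$, then $\calB(D)=\mu(M)/4-\chi(D)/8$.
\end{thm}

\begin{proof}
Take $r$ as in Theorem \ref{thmQ}, normalized so that $|\det H|=1+O(r^3)$. Let $c_1,c_2$ be the Chern forms of $\wh\Theta$. From $\log\tau(x)=-x/2-x^2/24+O(x^4)$ we find
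$$
\Phi_0=\frac38,\qquad \Phi_1=-\frac38c_1,\qquad \Phi_2=\frac18c_2+\frac1{12}c_1^2 .
$$
We have $c_1=-dd^c\log|\det H|$. So $\int_Dc_1^2=0$, and the forms $d\vp\wedge d^c\vp\wedge c_1$ and $\omega\wedge c_1$ are smooth on $\conj D$. In particular, the term $p=1$ of \eqref{BQ} vanishes.

By its homogeneity, $\beta$ is a linear combination of $dd^cS\wedge\omega$, $S^2\omega^2$ and the two characteristic forms of $g$ of top degree, where $S$ is the scalar curvature. The characteristic forms are polynomials in $\omega$, $c_1$ and $c_2$, by the proof of Proposition \ref{todd}. Each of their terms is smooth or $\equiv0$. Moreover $S\omega^2$ is a constant multiple of $(c_1-3\omega)\wedge\omega$, so $S$ is constant modulo $O(r^3)$. Hence $S^2\omega^2$ is a multiple of $\omega^2\equiv0$ plus a smooth form. It follows that $\lp\beta=0$, and
$$
\calB(D)=-\frac38\cdot\frac{\conj Q{}'}{8\pi^2}-\frac18\int_Dc_2 .
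$$
It remains to substitute $\conj Q{}'=-8\pi^2\mu$ \cite[Th.\ 6.6]{H2} and the renormalized Gauss-Bonnet formula $\int_Dc_2=\chi(D)+\mu(M)$ \cite{BE2}, \cite{M1}.
\end{proof}

\begin{rem}\rm
The signs and constants can be checked on the Reinhardt domains $D_a=\{|x|<a\}$, where $x_j+i\theta_j=\log z^j$. Their Bergman kernel has the same singularity as
$$
\frac{dx\,d\theta}{2\pi^2a}\int_0^\infty\lambda^2\,\frac{I_0(2\lambda|x|)}{I_1(2\lambda a)}\,d\lambda .
$$
Since $I_0(s)/I_1(s)=1+\frac1{2s}+\frac3{8s^2}+\frac3{8s^3}+\cdots$, we get $\psi=-3\,dx\,d\theta/(128\pi^2a^4)$ on the boundary. So \eqref{varB} gives $d\calB/da=-3\pi/(16a^3)$. On the other hand, the contact form $x\cdot d\theta$ has volume $8\pi^3a^2$, and its scalar curvature and torsion satisfy $\Scal=|A|=1/(2a^2)$. This gives $\mu=3\pi/(8a^2)$, in agreement with \eqref{dim2}. The example also shows that $\psi|_M$ can have a fixed sign if the hypothesis of Corollary \ref{corsign} is dropped.
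\end{rem}

\section{Appendix: moment identities of higher order}

Corollary \ref{corsign} concerns vector fields and the boundary value of $\psi$. It extends to differential operators and the full Taylor series of $\psi$.

We use the Berezin-Toeplitz star product of $\vp$. This is an associative product $a\star b=\sum_{j\ge0}k^{-j}C_j(a,b)$ on formal Laurent series in $1/k$ with smooth coefficients. The $C_j$ are bidifferential operators whose coefficients are universal polynomials in $g^{-1}$ and the derivatives of $g$. On a compact manifold, the product is characterized by $T_aT_b\sim T_{a\star b}$ for Toeplitz operators on $H^0(X,K_X\otimes L^k)$ \cite[Ch.\ 7]{MM}. It satisfies
\begin{gather}
a\star h=ah\quad(h\text{ holomorphic}),\qquad a\star(k\vp_j)=k\vp_ja-\pa_ja,\label{sep}\\
\int(a\star b-b\star a)\,\bfb=0\qquad(b\text{ compactly supported}).\label{trace}
\end{gather}
The identities \eqref{sep} are Karabegov's separation of variables \cite{Ka}, \cite{KS}, for the weight $e^{-k\vp}dV$. They express that $T_h$ and $T_{k\vp_j}$ act locally as $h$ and $\pa_j$. The identity \eqref{trace} follows from $\operatorname{Tr}T_a=\int aK_ke^{-k\vp}$. All of these are local identities, so they hold for every $\vp$, as in the proof of Proposition \ref{lagr}.

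\begin{thm}\label{thmmom}
Let $D\subset\bC^N$, and let $-\rho$ be strictly plurisubharmonic on $\conj D$. Let $Q=\sum_{1\le|\alpha|\le m}s_\alpha\pa^\alpha$, where the $s_\alpha$ are holomorphic in $D$ and smooth on $\conj D$. Then
\begin{equation}\label{Qlog}
\lp\big((Q\log\rho)\,\psi\big)=0 .
\end{equation}
In particular, if $\psi=\rho^{m-1}\wh\psi\,dV$ with $\wh\psi$ smooth, then \eqref{moment} holds for $s(z,\xi)=\sum_{|\alpha|=m}s_\alpha(z)\xi^\alpha$.
\end{thm}

\begin{proof}
For a holomorphic differential operator $P$ with transpose $P^t$, put
$$
\sigma_P=\rho^{-k}P^t\rho^k .
$$
This is a polynomial in $k$ with Laurent coefficients. By \eqref{sep}, we have $\sigma_{Ph}=\sigma_P\star h$ and $\sigma_{P\pa_j}=\sigma_P\star k\vp_j$. By associativity, $\sigma_{PP'}=\sigma_P\star\sigma_{P'}$ for all $P$ and $P'$.

Take $P=Q^t$ and write $P=\sum p_\alpha\pa^\alpha$. Then $P=[P_1,z^1]$ with $P_1=\sum(\alpha_1+1)^{-1}p_\alpha\pa^\alpha\pa_1$. Hence
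$$
\sigma:=\rho^{-k}Q\rho^k=\sigma_{P_1}\star z^1-z^1\star\sigma_{P_1}.
$$
By \eqref{trace}, Lemma \ref{lplem} (iv) applies to each coefficient of the operator $b\mapsto(\sigma_{P_1}\star b-b\star\sigma_{P_1})\,\bfb$. So $\lp(\sigma\bfb)=0$ as a formal series in $1/k$.

Now substitute \eqref{bexp}. Since $\sigma$ has a pole of order at most $m$ along $M$, the terms $B_j\rho^j$ with $j\ge m$ do not contribute. Therefore
$$
\sum_{j=0}^N\binom{k+N-j}{N-j}\lp\big(\sigma A_j\rho^{j-N-1}dV\big)+\sum_{j<m}c_j(k)\lp\big(\sigma B_j\rho^jdV\big)=0 .
$$
The left-hand side is a rational function of $k$ whose expansion at infinity vanishes. So it is identically zero, and we may let $k\to0$. As $Q1=0$, we have $\sigma=k\,Q\log\rho+O(k^2)$, while $k\,c_j(k)\to-1$ for every $j$. The first sum thus tends to $0$, and the second tends to
$$
-\lp\Big((Q\log\rho)\sum_{j<m}B_j\rho^j\,dV\Big).
$$
By Lemma \ref{hartogs}, this proves \eqref{Qlog}.

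Finally, $Q\log\rho=(-1)^{m-1}(m-1)!\,s(z,\pa\rho)\rho^{-m}+O(\rho^{1-m})$. If $\psi=\rho^{m-1}\wh\psi\,dV$, then the form in \eqref{Qlog} has a simple pole, and \eqref{moment} follows.
\end{proof}

The integral in \eqref{moment} does not depend on the choice of defining function, so the condition on $\rho$ is no restriction there. Taking $s=(Z\cdot\xi)^m$ for a holomorphic vector field $Z$, we obtain the following extension of Corollary \ref{corsign}. If $|\arg(-Z\rho)|<\pi/(2m)$ on $M$ and $\psi$ vanishes to order exactly $m-1$ along $M$, then its leading coefficient $\wh\psi|_M$ takes both signs.

\end{document}
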